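\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[On the mass-critical Zakharov--Kuznetsov equation]
{Existence of small non-scattering solutions to the mass-critical Zakharov--Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

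\begin{abstract}
We construct global non-scattering Schwartz solutions of arbitrarily small mass to the focusing mass-critical Zakharov--Kuznetsov equation in the plane. Hence scattering below the ground state fails for this equation, and so does small data scattering in every $H^k$. The solutions contain neither solitons nor radiation. The same construction gives a counterexample to soliton resolution for the mass-critical generalized KdV equation. The proof rests on an approximation, to all orders and for all large times, of an oscillating wave packet by the ground state of the nonlinear Schr\"odinger equation, and on an almost conserved functional which replaces the missing phase invariance.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the focusing mass-critical generalized Zakharov--Kuznetsov equation
\begin{equation}\tag{gZK}\label{gZK}
\left\{
\begin{aligned}
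&\pt_tu+\pt_{x_1}(\Delta u+u^p)=0,&&t\in\R,\ x\in\R^d,\\
&u(0,x)=u_0(x),&&x\in\R^d,
\end{aligned}\right.
\end{equation}
where $u$ is real-valued, $d\in\{1,2\}$ and $p=1+4/d$. For $d=2$ this is the modified Zakharov--Kuznetsov equation, a variant of the model \cite{ZK} for ion acoustic waves in a magnetized plasma. For $d=1$ it is the quintic generalized Korteweg--de Vries (gKdV) equation.

The flow conserves the mass $M[u]=\|u\|_{L^2}^2$, which is also invariant under the scaling $u\mapsto h^{d/2}u(h^3t,hx)$. The positive radial solution $Q\in H^1$ of $-\Delta Q+Q=Q^p$ gives the soliton $Q(x-te_1)$. By conservation of energy and the sharp Gagliardo--Nirenberg inequality \cite{We1}, $H^1$-solutions with $M[u]<M[Q]$ are global; see \cite{BL} for $d=2$. We say that $u$ \emph{scatters} if $e^{t\pt_{x_1}\Delta}u(t)$ converges in $L^2$ as $t\to\infty$. Our aim is to decide whether such solutions always scatter when $d=2$.

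The analogous statement for the mass-critical nonlinear Schr\"odinger equation (NLS) is a theorem of Dodson \cite{Do}. For gKdV it was formulated as a conjecture in \cite{KKSV}, and it is classical for small mass. For $d=2$, Klein--Roudenko--Stoilov \cite{KRS} conjectured on numerical grounds that Schwartz solutions with $M[u]<M[Q]$ disperse. Local well-posedness holds in $H^{1/4}(\R^2)$ \cite{Ki}, and small data scattering is known for higher powers \cite{FLP,RV,Gr}. For the cubic power, Anjolras \cite{An} proved scattering for data that are small in a weighted space. Correia--Kinoshita \cite{CK} proved it for data that are small in a critical space with a singular Fourier weight. To our knowledge, it has been open whether smallness in $L^2$, in $H^1$, or in any $H^k$ suffices.

A related question is the soliton resolution conjecture, which predicts that a global solution splits into modulated solitons and radiation; see \cite{MP} for its discussion in the case of critical gKdV. Many regimes are known for that equation \cite{MMR,MP,LY}, including the flattening solitons of Martel--Pilod \cite{MP}. In those works the non-radiative part consists of rescaled copies of $\pm Q$. For the energy-critical wave equation, Chen--Holmer--Shen \cite{CHS} recently disproved a fixed-profile form of the conjecture by means of a stationary state whose shape keeps changing.

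Our starting point is an idea used by Masaki and Segata \cite{MS}, which goes back to \cite{CCT,Ta,KKSV}. Translation in Fourier space is not a symmetry of a KdV type equation, and it links the equation to NLS. One expands the nonlinearity in a Fourier series in the phase of the carrier wave. The first harmonic gives NLS, and a corrector removes the others. In \cite{MS} the NLS solution is assumed to scatter, and the link serves to exclude oscillating profiles. We apply it to the NLS ground state in order to produce one.

Let us describe the link for \eqref{gZK}. Take the carrier frequency $\zeta_0=(1,\eta)$ with $0\le\eta<\sqrt3$. If $d=1$, then $\eta=0$ and all second components are omitted. Set
\[
\delta=\sqrt{3-\eta^2},\quad \omega_0=|\zeta_0|^2=4-\delta^2,\quad
c_0=\omega_0e_1+2\zeta_0,\quad Ax=\Big(\frac{x_1-\eta x_2}{\delta},x_2\Big).
\]
Let $\kappa=3^{-1/2}$ if $d=2$ and $\kappa=10^{-1/4}$ if $d=1$. The NLS ground state of width $1/\eps$ corresponds to the wave packet
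\begin{equation}\label{packet}
2\kappa\,\eps^{d/2}Q\big(\eps A(x-X)\big)\cos(\zeta_0\cdot x+\gamma),
\end{equation}
whose mass tends to $2\kappa^2\delta M[Q]$ as $\eps\to0$. In the plane the curvature of the dispersion relation degenerates as $\eta\to\sqrt3$, and this mass tends to zero. We meet two difficulties in turning \eqref{packet} into a solution.

The first is that the approximation must hold over infinitely many NLS periods, so that small corrections decide the dynamics. We find that they impose the law $\ddot\lambda\approx-\mu\lambda^{-5}$ on the width $\lambda=1/\eps$, and we prove that $\mu>0$. The zero energy orbit $\lambda\sim t^{1/3}$ spreads too slowly to scatter. Laws of this kind for perturbed critical NLS appear in \cite{FP}. Our expansion is modelled on those of Rapha\"el--Szeftel \cite{RS} and Le Coz--Martel--Rapha\"el \cite{LMR}.

The second difficulty is stability. Energy estimates near the NLS ground state use phase invariance, which \eqref{gZK} lacks. Its physical substitute, the wave action \cite{Wh}, is only an adiabatic invariant. We realize it by a Fourier multiplier which is $2\zeta_0$-periodic up to a linear function. This gives a coercive functional with relative error $O(1/t)$. We then solve backward from infinity, as in \cite{Me,Ma}.

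\subsection{Main results}
Our solutions have the following property: for every $\psi\in L^2(\R^d)$,
\begin{equation}\label{orth}
\lim_{t\to\infty}\ \sup_{h>0,\ s\in\R,\ y\in\R^d}
\Big|\int u(t,x)\,h^{d/2}\big(e^{-s\pt_{x_1}\Delta}\psi\big)(h(x-y))\,dx\Big|=0.
\end{equation}
Free waves and modulated solitons are functions of the form tested in \eqref{orth}. So are breathers, up to $o(1)$ along subsequences. By conservation of mass, a nonzero solution satisfying \eqref{orth} cannot be a finite sum of such terms plus $o(1)$ in $L^2$, even along a sequence of times. In particular it does not scatter.

\begin{theorem}\label{thm:ZK}
Let $d=2$ and $0<M_0\le\frac34M[Q]$. There exists $u_0\in\cS(\R^2)$ with $M[u_0]=M_0$ whose solution exists for all $t\ge0$, is bounded there in every $H^k$, and satisfies \eqref{orth}.
\end{theorem}

\begin{corollary}\label{cor}
Let $d=2$. For every $k$, there are Schwartz data of arbitrarily small $H^k$-norm whose solutions do not scatter.
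\end{corollary}

\begin{theorem}\label{thm:KdV}
Let $d=1$. There exists $u_0\in\cS(\R)$ with $M[u_0]=\sqrt{6/5}\,M[Q]$ whose solution exists for all $t\ge0$, is bounded there in every $H^k$, and satisfies \eqref{orth}. Hence soliton resolution fails for the mass-critical gKdV equation.
\end{theorem}

In both theorems, $u(t)$ equals \eqref{packet} up to $O(t^{-1/3})$ in every $H^k$, where $\eps t^{1/3}$ has a positive limit, $X=-c_0t+O(t^{1/3})$ and $\gamma=\omega_0t+O(t^{1/3})$.

\begin{remark}
The solutions decay in $L^\infty$, so they disperse in that weak sense. We expect them to be unstable, and we claim nothing about generic data. Since $\sqrt{6/5}>1$, Theorem \ref{thm:KdV} is consistent with the conjecture in \cite{KKSV}. The fraction $3/4$ comes from rough bounds in Appendix \ref{app} and is not optimal.
\end{remark}

Section \ref{sec:notation} collects notation. In Section \ref{sec:main} we deduce the main results from two tools, an embedding theorem and a stability estimate. These are proved in Sections \ref{sec:embed} and \ref{sec:stab}. The sign of $\mu$ is determined in Appendix \ref{app}.

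\section{Notations and basic facts}\label{sec:notation}

We write $\|\cdot\|$ and $\ip\cdot\cdot$ for the norm and real inner product of $L^2$, and $D=-i\nabla$. Constants may depend on $\eta$. The symbol $O(t^{-\infty})$ means $O(t^{-N})$ for every $N$. We use the classical fact, given by the energy method, that $H^\infty$ data have a unique local $H^\infty$-solution, which continues as long as its $H^3$-norm is bounded.

\subsection{Linearized operators}
The variable of $Q$ is denoted by $z$, and $\pt_j=\pt_{z_j}$. Put
\[
m=M[Q],\quad\Lambda=\tfrac d2+z\cdot\nabla,\quad L_+=-\Delta+1-pQ^{p-1},\quad L_-=-\Delta+1-Q^{p-1}.
\]
We recall the following facts \cite{We2,Kw}; see also \cite{RS,LMR}. The Pohozaev identities give $\|\pt_jQ\|^2=m/2$. We have $L_-\ge0$, $\ker L_-=\R Q$ and $\ker L_+=\operatorname{span}\{\pt_jQ\}$. Each $L_\pm$ maps $\cS$ onto the Schwartz functions orthogonal to its kernel. Further,
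\[
L_-(zQ)=-2\nabla Q,\quad L_-(|z|^2Q)=-4\Lambda Q,\quad L_+\Lambda Q=-2Q.
\]
The radial solution of $L_+\rho=|z|^2Q$ therefore satisfies $\ip\rho Q=\frac12\|zQ\|^2\ne0$. Finally, there are $c,C>0$ such that, for $y=y_1+iy_2\in H^1$,
\begin{multline}\label{coer}
\ip{L_+y_1}{y_1}+\ip{L_-y_2}{y_2}\ge c\|y\|_{H^1}^2\\
-C\big(\ip{y_1}Q^2+|\ip{y_1}{zQ}|^2+\ip{y_1}{|z|^2Q}^2+\ip{y_2}\rho^2\big).
\end{multline}

\subsection{The dispersion relation}
Let $\omega(\zeta)=\zeta_1|\zeta|^2$ and $q(k)=|k|^2+2k_1\,\zeta_0\cdot k$. For $k=A^{T}\xi$ we have $k_1=\xi_1/\delta$, $q(k)=|\xi|^2$, and
\begin{equation}\label{disp}
\omega(\zeta_0+k)=\omega_0+c_0\cdot k+(1+k_1)|\xi|^2+\cC(\xi),
\end{equation}
where
\[
\cC(\xi)=-2k_1^2\,\zeta_0\cdot k=-2\delta^{-3}\xi_1^2\big((\delta^2-2)\xi_1+\eta\delta\xi_2\big).
\]
Put $\ell=-\delta^{-3}(3(\delta^2-2),\eta\delta)$ and $f=\cC(\nabla)Q+\ell\cdot\nabla Q$. Since
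\[
\ip{\cC(\nabla)Q}{zQ}=\tfrac12\ip{(\nabla\cC)(D)Q}Q=\tfrac m2\ell,
\]
the odd function $f$ is orthogonal to $zQ$. Let $g$ be the odd solution of $L_-g=f$. Then $\ip g{\nabla Q}=0$. Set $\nu=1/(24\omega_0)$ if $d=2$ and $\nu=19/120$ if $d=1$, and define
\begin{equation}\label{Theta}
\Theta=2\ip fg+\frac{2\nu}p\int Q^{2p}-\frac m{2\delta^2}
+\frac{2-\delta^2}{\delta^4}\big(4\|\pt_1^2Q\|^2-3m\big),\qquad
\mu=\frac{4\Theta}{\|zQ\|^2}.
\end{equation}

\begin{proposition}\label{prop:sign}
We have $\Theta>0$ if $d=2$ and $\delta^2\le4/3$, and also if $d=1$.
\end{proposition}

\subsection{Wave packets}
Let $\cS_{\rm odd}$ be the Fr\'echet space of real Schwartz functions $P(z,\theta)$ on $\R^d\times(\R/2\pi\mathbb Z)$ with $P(z,\theta+\pi)=-P(z,\theta)$. We denote by $P_l$ the coefficient of $e^{il\theta}$, and we write $[y]=\kappa(ye^{i\theta}+\bar ye^{-i\theta})$. The choice of $\kappa$ gives $([y]^p)_1=\kappa|y|^{p-1}y$.

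Our parameters are $\gamma\in\R$, $X\in\R^d$ and $a=(\eps,b,v,\beta)\in\R\times\R\times\R^d\times\R$. Profiles are evaluated at
\[
z=\eps A(x-X),\qquad\theta=\zeta_0\cdot x+\gamma ,
\]
so that $dx=\delta\eps^{-d}dz$. Put $v^\flat=v+\frac\eps{2\delta}e_1$ and $v^\sharp=v^\flat+\frac\eps2\ell$. Given $F(a)\in\R^d$ and $G(a)\in\R$, let $Z$ be the vector field
\begin{equation}\label{Z}
\dot\gamma=\omega_0-\eps^2,\quad
\dot X=-c_0+\eps^2e_1-2\eps A^{-1}v^\sharp,\quad
\dot a=\eps^2(b\eps,\beta,F,G).
\end{equation}
We also use the rescaled parameters $(\bar b,\bar v,\bar\beta)=(b/\eps,v/\eps,\beta/\eps^2)$.

\section{Proof of main theorems}\label{sec:main}

\subsection{Two tools}
The first tool is a family of approximate solutions.

\begin{theorem}[Embedding of the NLS ground state]\label{thm:embed}
Assume $\Theta>0$. There are smooth functions $F,G$ and a smooth map $a\mapsto\Phi(a)\in\cS_{\rm odd}$, defined near $a=0$, with the following properties.

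(i) The function $\phi=\eps^{d/2}\Phi(a;z,\theta)$ satisfies
\begin{equation}\label{pot}
Z\phi+\pt_{x_1}\Delta\phi+(\pt_{x_1}\phi)^p=\eps^{d/2}r(a;z,\theta),
\end{equation}
where $a\mapsto r(a)\in\cS_{\rm odd}$ is smooth and vanishes to infinite order at $a=0$.

(ii) At $a=0$,
\[
\pt_\theta\Phi=[Q],\quad\pt_b\Phi=[\tfrac14|z|^2Q],\quad\pt_{v_j}\Phi=[z_jQ],\quad\pt_\beta\Phi=[-\tfrac i4\rho].
\]

(iii) The $Z$-derivatives of $\log\eps,\bar b,\bar v,\bar\beta$ equal $\eps^3$ times smooth functions of $(\eps,\bar b,\bar v,\bar\beta)$. There is an integral curve of $Z$, defined for large $t$, along which $(\bar b,\bar v,\bar\beta)$ converges and $\eps^{-3}/t\to3\sqrt{\mu/2}$.
\end{theorem}

Along this curve we put $U(t)=\pt_{x_1}\phi$. Then
\begin{equation}\label{U}
U=\eps^{d/2}\big([Q]+O_{\cS_{\rm odd}}(\eps)\big),\qquad
R:=\pt_tU+\pt_{x_1}(\Delta U+U^p)=O(t^{-\infty})
\end{equation}
in every Schwartz seminorm. The second tool is a stability estimate backward in time.

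\begin{theorem}[Long time stability]\label{thm:stab}
There is $T_0$ such that, for every $T\ge T_0$, the solution $u^T$ of \eqref{gZK} with $u^T(T)=U(T)$ exists on $[T_0,T]$ and satisfies there
\[
\|u^T(t)-U(t)\|_{H^k}\le C_{k,N}t^{-N}
\]
for all $k,N$, with constants independent of $T$.
\end{theorem}

\subsection{Proof of Theorems \ref{thm:ZK} and \ref{thm:KdV}}
If $d=2$, we choose $\delta=3M_0/(2m)$. Then $\delta^2\le81/64<4/3$. Thus $\Theta>0$ in both dimensions, by Proposition \ref{prop:sign}.

\subsubsection*{Step 1}
By Theorem \ref{thm:stab}, the equation and the Arzel\`a--Ascoli theorem, $u^{T_n}$ converges in $C^\infty_{\rm loc}$ for some $T_n\to\infty$. The limit $u$ solves \eqref{gZK} on $[T_0,\infty)$, and $w=u-U$ is $O(t^{-\infty})$ in every $H^k$. The asymptotics stated in the introduction follow from \eqref{U} and \eqref{Z}. The mass of $u$ is $\lim\|U(t)\|^2=2\kappa^2\delta m$. This is $M_0$ if $d=2$, and $\sqrt{6/5}\,m$ if $d=1$.

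\subsubsection*{Step 2}
We show that $u(t)\in\cS$. Suppose that $\int\langle x\rangle^j|\pt^\alpha w|^2=O(t^{-\infty})$ for all $\alpha$. This is true for $j=0$. The bounded weight $\varpi=\langle x\rangle^{j+1}\langle x/L\rangle^{-j-1}$ has derivatives $O(\langle x\rangle^j)$, uniformly in $L\ge1$. Also, $\langle x\rangle^{j+1}\pt^\alpha U=O(t^{j+1})$ in $L^\infty$. Using the equation for $w$, and integrating by parts in the linear term and in $\pt_{x_1}(w^p)$, we get
\[
\Big|\frac d{dt}\int\varpi w^2\Big|\lesssim\int\langle x\rangle^j(|\nabla w|^2+w^2)+t^{j+1}\|w\|_{H^1}^2+\|\langle x\rangle^{j+1}R\|\,\|w\|.
\]
Integrating over $[t,\infty)$ and letting $L\to\infty$ gives $\int\langle x\rangle^{j+1}w^2=O(t^{-\infty})$. Integration by parts then yields
\[
\int\langle x\rangle^{j+\frac12}|\pt^\alpha w|^2\lesssim\|\langle x\rangle^{\frac{j+1}2}w\|\sum_{|\alpha'|\le2|\alpha|}\|\langle x\rangle^{\frac j2}\pt^{\alpha'}w\|=O(t^{-\infty}).
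\]
So the hypothesis holds for $j+1/2$, and hence for all $j$. We take $u_0=u(T_0)$.

\subsubsection*{Step 3}
Fix a small $r>0$ and let $E_r=\{\zeta:|\log(|\zeta|/|\zeta_0|)|\le r\}$. By \eqref{U}, $\|\hat u(t)\|_{L^2(E_r^c)}\to0$. By Plancherel's theorem, the upper limit in \eqref{orth} is therefore at most
\[
\|u_0\|\sup_{h>0}\|\hat\psi\|_{L^2(h^{-1}E_r)}.
\]
This tends to zero with $r$, because $|\hat\psi|^2d\zeta$ induces a finite absolutely continuous measure in the variable $\log|\zeta|$. This proves both theorems. \qed

\medskip
Corollary \ref{cor} follows by taking $M_0$ small and rescaling, since $\|hu_0(h\,\cdot)\|_{H^k}^2\to M_0$ as $h\to0$.

\section{Embedding NLS into gZK}\label{sec:embed}

In this section we prove Theorem \ref{thm:embed}. We first work with formal power series in $a$. The variables $\eps,b,v$ have weight one, and $\beta$ has weight two. A superscript $(j)$ denotes the part of weight $j$. We require $F$ to start at weight two and $G$ at weight three. Then
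\[
\cD=b\eps\pt_\eps+\beta\pt_b+F\cdot\pt_v+G\pt_\beta
\]
raises the weight by at least one.

\subsection{The profile equation}
On profiles, $\nabla_x$ acts as $\tilde\nabla=\zeta_0\pt_\theta+\eps A^T\nabla$, whose first component is $\tilde\pt=\pt_\theta+\eps\delta^{-1}\pt_1$. By \eqref{Z}, the equation $ZU+\pt_{x_1}(\Delta U+U^p)=0$ for $U=\eps^{d/2}P$ reads
\begin{equation}\label{E}
(\omega_0\pt_\theta+\eps Ac_0\cdot\nabla+\tilde\pt\tilde\nabla^2)P
+\eps^2\tilde\pt(P^p-P)+\eps^2(2v^\sharp\cdot\nabla+b\Lambda+\cD)P=0.
\end{equation}
On the $l$-th harmonic, the first operator has symbol $i(l\omega_0+c_0\cdot k-\omega(l\zeta_0+k))$ with $k=\eps A^T\xi$. We look for $P=[W]+\eps^2Y$, where $W^{(0)}=Q$ and $Y$ contains only odd harmonics with $|l|\ge3$.

For $|l|\ge3$ the symbol is $-i(l^3-l)\omega_0+O(\eps)$. Hence \eqref{E} determines $Y^{(j)}$ from $W,F,G$ up to weight $j$ and from $Y$ below weight $j$. Each $Y^{(j)}$ has finitely many harmonics, and
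\[
Y_l^{(0)}=\frac{([Q]^p)_l}{(l^2-1)\omega_0}.
\]
For $d=2$ we have $Y_3^{(0)}=\kappa^3Q^3/(8\omega_0)$ and $(3[Q]^2Y^{(0)})_1=3\kappa^2Q^2Y_3^{(0)}$. For $d=1$ we have $Y_3^{(0)}=\frac58\kappa^5Q^5$, $Y_5^{(0)}=\frac1{24}\kappa^5Q^5$ and $(5[Q]^4Y^{(0)})_1=5\kappa^4Q^4(5Y_3^{(0)}+Y_5^{(0)})$. In both cases
\[
\mathcal N:=\kappa^{-1}(P^p)_1=|W|^{p-1}W+\nu\eps^2Q^{2p-1}+(\text{weight}\ge3).
\]

For $l=1$ we use \eqref{disp} and $\cC(D)=i\cC(\nabla)$. Define the skew-adjoint operators
\[
B=2v^\sharp\cdot\nabla+\eps\cC(\nabla),\qquad K=B+b\Lambda,
\]
and the series $J=(1+\eps D_1/\delta)^{-1}=1+i\eps\delta^{-1}\pt_1+\cdots$. The first harmonic of \eqref{E}, multiplied by $i\kappa^{-1}\eps^{-2}J$, is the perturbed NLS
\begin{equation}\label{E1}
(1-\Delta)W-\mathcal N+iJ(K+\cD)W=0.
\end{equation}

\begin{lemma}\label{lem:formal}
Equation \eqref{E} has a formal solution with
\[
F^{(2)}=-bv,\qquad G^{(3)}=2b(\mu\eps^2-\beta),
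\]
and with $\pt_bW=\frac i4|z|^2Q$, $\pt_{v_j}W=iz_jQ$, $\pt_\beta W=\frac14\rho$ at $a=0$.
\end{lemma}

\begin{proof}
\emph{Weight one.} With $W^{(1)}=ih$ and $h$ real, \eqref{E1} becomes $L_-h=-KQ$. Since $BQ=2v^\flat\cdot\nabla Q+\eps f$, a solution is
\[
h=\tfrac b4|z|^2Q+h_o,\qquad h_o=v^\flat\cdot zQ-\eps g.
\]
We have $L_-h_o=-BQ$ and
\begin{equation}\label{h}
\ip h{\nabla Q}=-\tfrac m2v^\flat,\qquad\ip{L_-h_o}{h_o}=m|v^\flat|^2+\eps^2\ip fg.
\end{equation}

\emph{Weight two.} All source terms are real, so we take $W^{(2)}$ real. Keeping only terms of weight two, we must solve
\begin{equation}\label{W2}
L_+W^{(2)}=\tfrac{p-1}2Q^{p-2}h^2+(K+\cD)h+\tfrac\eps\delta\pt_1KQ+\nu\eps^2Q^{2p-1}.
\end{equation}
The identity $[L_-,\pt_j]=(p-1)Q^{p-2}\pt_jQ$ gives
\[
\ip{\tfrac{p-1}2Q^{p-2}h^2+Kh}{\pt_jQ}=\ip{\pt_jh}{L_-h}-\ip h{K\pt_jQ}
=\ip h{[\pt_j,K]Q}=b\ip h{\pt_jQ}.
\]
If $S$ is a symmetric constant coefficient operator, homogeneous of degree $n$, then
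\begin{equation}\label{hom}
\ip{SQ}{\Lambda Q}=\tfrac n2\ip{SQ}Q.
\end{equation}
By parity and \eqref{hom}, $\ip{\pt_1KQ}{\nabla Q}=\frac m2be_1$. In view of \eqref{h}, the right side of \eqref{W2} is orthogonal to $\nabla Q$ exactly when $(\cD+b)v^\flat=b\eps\delta^{-1}e_1$ at weight two. This means $F^{(2)}=-bv$. We choose the solution $W^{(2)}$ orthogonal to $\nabla Q$. Then $\pt_\beta W^{(2)}=\rho/4$.

\emph{Higher weights.} At weight $j\ge3$, equation \eqref{E1} has the form
\[
L_+\Re W^{(j)}+iL_-\Im W^{(j)}-F^{(j)}\cdot zQ+\tfrac i4G^{(j)}\rho=S_j,
\]
where $S_j$ is determined by lower weights and has Schwartz coefficients. Since $\ip{z_iQ}{\pt_jQ}=-\frac m2\delta_{ij}$ and $\ip\rho Q\ne0$, we can choose $F^{(j)}$ and $G^{(j)}$ so that both solvability conditions hold. We then solve for $W^{(j)}$ and afterwards for $Y^{(j)}$.

\emph{The mass.} It remains to find $G^{(3)}$. We have $\|W\|^2=m+M_2+(\text{weight}\ge3)$, where
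\[
M_2=\|h\|^2+2\ip{W^{(2)}}Q=\|h\|^2-\ip{L_+W^{(2)}}{\Lambda Q}.
\]
From $[L_-,\Lambda]=2(L_--1)+(p-1)Q^{p-2}\Lambda Q$ we obtain
\[
\ip{\tfrac{p-1}2Q^{p-2}h^2+Kh}{\Lambda Q}=\|h\|^2-\ip{L_-h}h-\ip h{[K,\Lambda]Q}.
\]
Here $[K,\Lambda]=3B-4v^\sharp\cdot\nabla$. By parity, \eqref{h} and \eqref{hom},
\begin{align*}
\ip{L_-h}h+\ip h{[K,\Lambda]Q}&=\tfrac{b^2}4\|zQ\|^2-2m|v^\flat|^2-2\eps^2\ip fg+2m\,v^\sharp\cdot v^\flat,\\
\ip{\cD h}{\Lambda Q}&=-\tfrac\beta4\|zQ\|^2,\\
\ip{\pt_1KQ}{\Lambda Q}&=-mv_1^\sharp-4\eps\delta^{-3}(\delta^2-2)\|\pt_1^2Q\|^2.
\end{align*}
Also $\ip{Q^{2p-1}}{\Lambda Q}=\frac2p\int Q^{2p}$. We insert these identities and the definitions of $v^\flat$ and $v^\sharp$ into \eqref{W2}. The result is
\[
M_2=\tfrac14\|zQ\|^2(b^2+\beta)+m\eps(\ell+\delta^{-1}e_1)\cdot v-\Theta\eps^2.
\]
Multiplying \eqref{E} by $P$ and integrating in $(z,\theta)$ gives $\cD\iint P^2=0$. The harmonics $\eps^2Y$ contribute to $\iint P^2$ only from weight four on. So $\cD M_2$ vanishes at weight three, as does $\cD(\eps v)$. That is,
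\[
\tfrac14\|zQ\|^2(2b\beta+G^{(3)})=2\Theta b\eps^2,
\]
which is the stated formula.
\end{proof}

\subsection{Proof of Theorem \ref{thm:embed}}
The operator $\tilde\pt$ is invertible on formal series with coefficients in $\cS_{\rm odd}$, because $\pt_\theta$ is invertible on $\cS_{\rm odd}$. It commutes with $b\Lambda+\cD$, because $[\Lambda,\pt_1]=-\pt_1$ and $\cD\eps=b\eps$. Hence $\Phi=\tilde\pt^{-1}P$ solves \eqref{pot} formally with $r=0$. By Borel's lemma, which holds for Fr\'echet-valued functions, there are smooth $\Phi,F,G$ with these Taylor series. This gives (i), and (ii) follows from Lemma \ref{lem:formal}.

With the new time $d\tau=\eps^3dt$, the equation for $a$ becomes
\[
\eps'=\bar b\eps,\quad\bar b'=\bar\beta-\bar b^2,\quad
\bar v'=-2\bar b\bar v+O(\eps),\quad\bar\beta'=2\bar b(\mu-2\bar\beta)+O(\eps).
\]
Each $O(\eps)$ term is $\eps$ times a smooth function. Put $b_*=\sqrt{\mu/2}$. The point $(0,-b_*,0,\mu/2)$ is an equilibrium. The plane $\{\eps=0\}$ is invariant and carries the eigenvalues $2b_*$ and $4b_*$. The remaining eigenvalue is $-b_*$. So the stable manifold is a curve transversal to this plane. On its branch with $\eps>0$ we have $\frac d{dt}\eps^{-3}=-3\bar b\to3b_*$. This proves (iii). \qed

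\section{Stability estimates}\label{sec:stab}

In this section we prove Theorem \ref{thm:stab}. Throughout, $t$ is large, $\eps^3\sim1/t$, and constants are independent of $T$. Put $V=pU^{p-1}$ and $H=(U+w)^p-U^p-Vw$. The difference $w=u^T-U$ solves
\begin{equation}\label{w}
\pt_tw+\pt_{x_1}(\Delta w+Vw+H)=-R,\qquad w(T)=0.
\end{equation}
If $\|w\|_{H^1}\le1$, then $\|H\|\lesssim\|w\|_{H^1}^2$.

\subsection{A substitute for phase invariance}
Write $\zeta=j\zeta_0+k$ with $j$ odd and $|k_1|\le1$, and define
\[
\Omega(\zeta)=-\omega_0\zeta_1-2(1-k_1^2)\,\zeta_0\cdot k,\qquad
\sigma(\zeta)=|\zeta|^2+\Omega(\zeta)/\zeta_1.
\]
The factor $1-k_1^2$ vanishes where two strips meet, so $\Omega$ is locally Lipschitz. It is odd, both $\Omega$ and $\Omega/\zeta_1$ are $O(\langle\zeta\rangle)$, and
\begin{equation}\label{per}
\Omega(\zeta+2\zeta_0)=\Omega(\zeta)-2\omega_0.
\end{equation}

\begin{lemma}\label{lem:sigma}
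We have $\sigma(\zeta)=q(\zeta-\zeta_0)$ for $0<\zeta_1\le2$, and $\sigma(\zeta)\sim\dist(\zeta,\{\pm\zeta_0\})^2$ for all $\zeta$ with $\zeta_1\neq0$.
\end{lemma}

\begin{proof}
As $\sigma$ is even, we may assume $\zeta_1>0$. Put $\tau=(1-k_1^2)/\zeta_1$, so that $\sigma=|\zeta|^2-\omega_0-2\tau\,\zeta_0\cdot k$. If $j=1$, then $\tau=1-k_1$ and $\sigma=q(k)$, which is positive definite. If $j\ge3$, then $0\le\tau\le1/2$. Since $\omega_0\ge1$,
\[
\sigma=|\zeta-\tau\zeta_0|^2-\omega_0+\omega_0\tau(2j-\tau)\ge\zeta_1^2-2\tau k_1-\omega_0\ge4-\omega_0>0.
\]
For the last step, note that $\zeta_1\ge2$ always, and $\zeta_1\ge3$ if $k_1>0$. Finally, $\sigma=|\zeta|^2+O(\langle\zeta\rangle)$.
\end{proof}

We introduce the norm $\|w\|_t^2=\ip{(\sigma(D)+\eps^2)w}w$. It satisfies $\eps\|w\|_{H^1}\lesssim\|w\|_t\lesssim\|w\|_{H^1}$. Our functional is
\[
\cF=\|w\|_t^2-\frac2{p+1}\int\big((U+w)^{p+1}-U^{p+1}-(p+1)U^pw\big).
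\]

\begin{lemma}[Almost conservation]\label{lem:cons}
If $\|w\|_{H^1}\le1$, then
\[
|\dot\cF|\lesssim t^{-1}\|w\|_t^2+\|w\|_{H^1}^3+\|R\|_{H^1}\|w\|_{H^1}.
\]
\end{lemma}

\begin{proof}
Modulo the last two terms of the claimed bound, \eqref{w} gives the following derivatives. The part of $\cF$ made of $\|\nabla w\|^2$ and the integral has derivative $-\int V_tw^2$. The term $\|w\|^2$ has derivative $-\int(\pt_{x_1}V)w^2$. The term with symbol $\Omega/\zeta_1$ has derivative $2\ip{i\Omega(D)w}{Vw}=-\ip{[i\Omega(D),V]w}w$. Since $\eps\dot\eps=O(\eps^5)$, it remains to prove
\begin{equation}\label{key}
\big|\ip{(V_t+\eps^2\pt_{x_1}V+[i\Omega(D),V])w}w\big|\lesssim\eps^3\|w\|_t^2.
\end{equation}

The profile of $V$ has only even harmonics and is $O(\eps^2)$ in the Schwartz class. Hence
\[
V=\eps^2\sum_{l\text{ even}}\int e^{i(l\zeta_0+k)\cdot x}V_l(k)\,dk,\qquad
\sum_l\int|k|^n|V_l(k)|\,dk\lesssim_n\eps^n .
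\]
By \eqref{Z} and $|a|\lesssim\eps$, the function $V_t+\eps^2\pt_{x_1}V$ is given by the same formula with the extra factor $i(l\omega_0+c_0\cdot k)$, up to $O(\eps^5)$ in $L^\infty$. This error is acceptable in \eqref{key}. The remaining operator sends the frequency $\zeta'$ to $\zeta=\zeta'+k+l\zeta_0$ with the factor
\[
i\big(l\omega_0+c_0\cdot k+\Omega(\zeta)-\Omega(\zeta')\big)=i\big(\tilde\Omega(\zeta'+k)-\tilde\Omega(\zeta')\big).
\]
Here $\tilde\Omega(\zeta)=\Omega(\zeta)+c_0\cdot\zeta$, and we used \eqref{per}.

In each strip, $\tilde\Omega(j\zeta_0+k')=2j\omega_0+2(k_1')^2\zeta_0\cdot k'$. Therefore $|\nabla\tilde\Omega|\lesssim d_0^2$, where $d_0$ is the distance to the set of odd multiples of $\zeta_0$. As $d_0(\zeta)=d_0(\zeta'+k)$, the factor is at most
\[
C|k|\,(d_0(\zeta)+|k|)\,(d_0(\zeta')+|k|).
\]
The Cauchy--Schwarz inequality bounds its contribution by $C\eps^3(\|d_0\hat w\|+\eps\|w\|)^2$. Since $d_0^2\lesssim\sigma$ by Lemma \ref{lem:sigma}, we obtain \eqref{key}.
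\end{proof}

\begin{lemma}[Coercivity]\label{lem:coer}
If $\|w\|_{H^1}\le1$, then
\[
\|w\|_t^2\lesssim\cF+\|w\|_{H^1}^3+\eps^2\sum_{\iota\in\{\gamma,b,v_j,\beta\}}\ip w{\pt_\iota\phi}^2.
\]
\end{lemma}

\begin{proof}
We have $\cF=\|w\|_t^2-\int Vw^2+O(\|w\|_{H^1}^3)$. Split $w=w_1+w_2$, where $\hat w_1$ is the restriction of $\hat w$ to the balls $|\zeta\mp\zeta_0|\le1/2$. Write
\[
w_1=\eps^{d/2}\big(y(z)e^{i\theta}+\overline{y(z)}e^{-i\theta}\big),\qquad y=y_1+iy_2,
\]
with the first term supported in frequency near $\zeta_0$. By Lemma \ref{lem:sigma},
\[
\|w\|_t^2=2\delta\eps^2\|y\|_{H^1}^2+\|w_2\|_t^2,\qquad\|w_2\|_t\sim\|w_2\|_{H^1}.
\]
The mean in $\theta$ of $p[Q]^{p-1}(ye^{i\theta}+\bar ye^{-i\theta})^2$ is $2Q^{p-1}(py_1^2+y_2^2)$. The other harmonics gain a factor $\eps$ after one integration by parts, because $|\nabla_z\theta|\sim1/\eps$. The terms of $\int Vw^2$ containing $w_2$ are $O(\eps^2\|w\|\|w_2\|)=O(\eps\|w\|_t^2)$. Thus, by \eqref{U},
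\[
\|w\|_t^2-\int Vw^2=2\delta\eps^2\big(\ip{L_+y_1}{y_1}+\ip{L_-y_2}{y_2}\big)+\|w_2\|_t^2+O(\eps\|w\|_t^2).
\]
Theorem \ref{thm:embed} (ii) gives $\pt_\iota\phi=\eps^{d/2}([e_\iota]+O(\eps))$, where $e_\iota$ is $Q$, $\frac14|z|^2Q$, $z_jQ$ or $-\frac i4\rho$. In the same way as above,
\[
\ip w{\pt_\iota\phi}=2\kappa\delta\ip y{e_\iota}+O(\eps\|y\|_{H^1}+\|w_2\|)=2\kappa\delta\ip y{e_\iota}+O(\|w\|_t).
\]
We apply \eqref{coer} and absorb the errors, using that $\eps$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}

\subsubsection*{Step 1. The degenerate directions}
Let $N$ be large, and suppose that $\|w\|_{H^1}\le t^{-N}$ on $[t_*,T]$. Use the coordinates $\Gamma=(\gamma,X,\log\eps,\bar b,\bar v,\bar\beta)$, and denote the components of $Z$ by $Z^i$. The functions $\psi_j=\pt_{\Gamma_j}\phi$ are bounded in $H^1$. Differentiating \eqref{pot} shows that, along the integral curve,
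\[
\pt_t\psi_j+\pt_{x_1}\Delta\psi_j+V\pt_{x_1}\psi_j=-\sum_i(\pt_{\Gamma_j}Z^i)\psi_i+O_{L^2}(t^{-\infty}).
\]
The left side is adjoint to the linear part of \eqref{w}. So $\alpha_j=\ip w{\psi_j}$ satisfies
\[
\dot\alpha_j=-\sum_i(\pt_{\Gamma_j}Z^i)\alpha_i+O_N(t^{-2N}),\qquad\alpha_j(T)=0.
\]
The field $Z$ does not depend on $(\gamma,X)$. Hence the components of $\alpha$ corresponding to $\gamma$ and $X$ are $O_N(t^{1-2N})$. They enter the other equations with bounded coefficients. The remaining coefficients are $O(\eps^3)$, by Theorem \ref{thm:embed} (iii). Thus
\[
|\dot\alpha|\le C_1t^{-1}|\alpha|+C_Nt^{1-2N},
\]
with $C_1$ independent of $N$. If $2N-2>C_1$, Gronwall's inequality gives $|\alpha|\lesssim_Nt^{2-2N}$.

\subsubsection*{Step 2. The energy space}
We have $\pt_b=\eps^{-1}\pt_{\bar b}$, $\pt_v=\eps^{-1}\pt_{\bar v}$ and $\pt_\beta=\eps^{-2}\pt_{\bar\beta}$. So the last term in Lemma \ref{lem:coer} is $O_N(t^{5-4N})$. For $N\ge5$, Lemmas \ref{lem:cons} and \ref{lem:coer} and $\cF(T)=0$ yield
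\[
\|w(t)\|_t^2\le C_2\int_t^T\|w(s)\|_s^2\,\frac{ds}s+C_Nt^{1-3N},
\]
with $C_2$ independent of $N$. If $3N-1>C_2$, we deduce $\|w\|_t^2\lesssim_Nt^{1-3N}$. Hence
\[
\|w\|_{H^1}\lesssim_Nt^{\frac56-\frac{3N}2},
\]
which is at most $\frac12t^{-N}$ when $t\ge T_N$, for some $T_N$ independent of $T$. By continuity, for every large $N$,
\begin{equation}\label{H1}
\|w(t)\|_{H^1}\le t^{-N}\quad\text{for all }t\in[T_N,T]\text{ in the interval of existence}.
\end{equation}

\subsubsection*{Step 3. Higher regularity}
We use Kato's smoothing identity \cite{Ka}. Fix $N_0\ge5$ for which \eqref{H1} holds. Suppose that $\|w\|_{H^3}\le t^{-2}$ on $[t_*,T]$, where $t_*\ge T_{N_0}$. Let $\chi=\arctan(\eps(x_1-X_1))$. Then $\chi_t$ is bounded, and $|\pt^\alpha V|\lesssim_\alpha\pt_{x_1}\chi$ for every multi-index $\alpha$. For $k\ge2$, put
\[
\mathcal E_k=\|w\|_{H^{k-1}}^2+t^{-2}\|w\|_{H^k}^2+t^2\|R\|_{H^k}^2.
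\]
The standard energy estimate bounds the contribution of $H$ by $C\|w\|_{W^{1,\infty}}\|w\|_{H^k}^2\lesssim\mathcal E_k$. After integration by parts, \eqref{w} therefore gives
\begin{align*}
\Big|\frac d{dt}\|\nabla^kw\|^2\Big|&\le C_k\int\pt_{x_1}\chi\,|\nabla^kw|^2+C_k\mathcal E_k,\\
\frac d{dt}\int\chi|\nabla^{k-1}w|^2&\le-\int\pt_{x_1}\chi\,|\nabla^kw|^2+C_k\mathcal E_k.
\end{align*}
Thus the derivative of $\|\nabla^kw\|^2-C_k\int\chi|\nabla^{k-1}w|^2$ is bounded below by $-C_k'\mathcal E_k$. Integrating up to $T$, we get
\[
\|w(t)\|_{H^k}^2\lesssim_k\|w(t)\|_{H^{k-1}}^2+\int_t^T\mathcal E_k\,ds.
\]
By Gronwall's inequality, a bound $\|w\|_{H^{k-1}}\lesssim t^{-N}$ with $N\ge1$ implies $\|w\|_{H^k}\lesssim t^{\frac12-N}$.

Starting from \eqref{H1}, we find $\|w\|_{H^3}\lesssim t^{1-N_0}$. This is at most $\frac12t^{-2}$ for $t\ge T_0$, if $T_0\geq T_{N_0}$ is large. By continuity, $u^T$ exists on $[T_0,T]$ and $\|w\|_{H^3}\le t^{-2}$ there. Now \eqref{H1} holds on $[T_0,T]$ for every $N$, up to a constant $C_N$. Induction on $k$ completes the proof. \qed

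\appendix
\section{On the sign of $\Theta$}\label{app}

We prove Proposition \ref{prop:sign}.

\subsection*{The case $d=2$}
Here $\|\nabla Q\|^2=m$ and $\int Q^4=2m$. Define $s$ by $\|\Delta Q\|^2=sm$. The equation for $Q$ gives $\int Q^6=(s+3)m$. Since $L_-\pt_1Q=2Q^2\pt_1Q$,
\[
\ip{L_-\pt_1Q}{\pt_1Q}=\int Q^2|\nabla Q|^2=\tfrac13\int(Q^6-Q^4)=\tfrac13(s+1)m.
\]
We also have $\ip{L_-z_1Q}{z_1Q}=m$ and $\ip{L_-z_1Q}{\pt_1Q}=-m$. The Cauchy--Schwarz inequality for the nonnegative form $L_-$ shows that $s\ge2$. As $Q$ is radial, $\|\pt_1^2Q\|^2=\frac38sm\ge\frac34m$. So the last term of $\Theta$ in \eqref{Theta} is nonnegative when $\delta^2\le2$.

Next, $0\le L_-\le1-\Delta$ implies
\[
\ip fg=\sup_{\varphi\in H^1}\big(2\ip f\varphi-\ip{L_-\varphi}\varphi\big)\ge\ip{(1-\Delta)^{-1}f}f.
\]
We have $|\hat f|=|\cC(\xi)-\ell\cdot\xi||\hat Q|$. In polar coordinates $(|\xi|,\vartheta)$, the third angular harmonic of $\cC(\xi)-\ell\cdot\xi$ is
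\[
-\tfrac12\delta^{-3}|\xi|^3\big((\delta^2-2)\cos3\vartheta+\eta\delta\sin3\vartheta\big),
\]
and $(\delta^2-2)^2+\eta^2\delta^2=4-\delta^2$. Keeping only this harmonic and applying the Cauchy--Schwarz inequality, we obtain
\[
\ip fg\ge\frac{4-\delta^2}{8\delta^6}\int\frac{|\xi|^6|\hat Q|^2}{1+|\xi|^2}\,d\xi
\ge\frac{4-\delta^2}{8\delta^6}\cdot\frac{s^2m}{s+1}\ge\frac{4-\delta^2}{6\delta^6}\,m.
\]
Since $\nu>0$, it follows that
\[
\Theta>\frac{8-2\delta^2-3\delta^4}{6\delta^6}\,m=\frac{(4-3\delta^2)(2+\delta^2)}{6\delta^6}\,m\ge0\qquad\text{for }\delta^2\le\tfrac43.
\]

\subsection*{The case $d=1$}
Here $\delta^2=3$, $Q^4=3\cosh^{-2}(2z)$ and $(Q')^2=Q^2-\frac13Q^6$. Hence
\[
\int Q^6=\tfrac32m,\qquad\int Q^{10}=\tfrac{27}8m,\qquad\|Q''\|^2=\tfrac{11}8m.
\]
We have $f=-\frac2{3\sqrt3}(Q'''+\frac32Q')$. Write $g=-\frac2{3\sqrt3}Q\varphi$. The equation $L_-g=f$ becomes
\[
-(Q^2\varphi')'=QQ'''+\tfrac32QQ'=\big(\tfrac54Q^2-\tfrac56Q^6\big)',
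\]
so that $\varphi'=\frac56Q^4-\frac54$. Therefore
\[
\ip fg=\tfrac4{27}\int Q^2(\varphi')^2=\tfrac4{27}\cdot\tfrac{25}{32}m=\tfrac{25}{216}m,
\]
and
\[
\Theta=\Big(\frac{25}{108}+\frac{171}{800}-\frac16-\frac5{18}\Big)m=\frac{17}{21600}\,m>0 .
\]
This completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{An} P. Anjolras, \emph{Scattering of the 2D modified Zakharov--Kuznetsov equation}, preprint (2025).
\bibitem{BL} H. Biagioni and F. Linares, \emph{Well-posedness results for the modified Zakharov--Kuznetsov equation}, in Nonlinear Equations: Methods, Models and Applications, Birkh\"auser, 2003.
\bibitem{CHS} X. Chen, J. Holmer and S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.
\bibitem{CCT} M. Christ, J. Colliander and T. Tao, \emph{Asymptotics, frequency modulation, and low regularity ill-posedness for canonical defocusing equations}, Amer. J. Math. 125 (2003).
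\bibitem{CK} S. Correia and S. Kinoshita, \emph{Global well-posedness and scattering for the 2D modified Zakharov--Kuznetsov equation}, preprint (2025).
\bibitem{Do} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. 285 (2015).
\bibitem{FLP} L. Farah, F. Linares and A. Pastor, \emph{A note on the 2D generalized Zakharov--Kuznetsov equation: local, global, and scattering results}, J. Differential Equations 253 (2012).
\bibitem{FP} G. Fibich and G. Papanicolaou, \emph{Self-focusing in the perturbed and unperturbed nonlinear Schr\"odinger equation in critical dimension}, SIAM J. Appl. Math. 60 (1999).
\bibitem{Gr} A. Gr\"unrock, \emph{On the generalized Zakharov--Kuznetsov equation at critical regularity}, preprint (2015).
\bibitem{Ka} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983).
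\bibitem{KKSV} R. Killip, S. Kwon, S. Shao and M. Visan, \emph{On the mass-critical generalized KdV equation}, Discrete Contin. Dyn. Syst. 32 (2012).
\bibitem{Ki} S. Kinoshita, \emph{Well-posedness for the Cauchy problem of the modified Zakharov--Kuznetsov equation}, Funkcial. Ekvac. 65 (2022).
\bibitem{KRS} C. Klein, S. Roudenko and N. Stoilov, \emph{Numerical study of Zakharov--Kuznetsov equations in two dimensions}, J. Nonlinear Sci. 31 (2021).
\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989).
\bibitem{LY} Y. Lan and X. Yuan, \emph{Construction of two-bubble blow-up solutions for the mass-critical gKdV equations}, arXiv:2602.17457.
\bibitem{LMR} S. Le Coz, Y. Martel and P. Rapha\"el, \emph{Minimal mass blow up solutions for a double power nonlinear Schr\"odinger equation}, Rev. Mat. Iberoam. 32 (2016).
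\bibitem{Ma} Y. Martel, \emph{Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations}, Amer. J. Math. 127 (2005).
\bibitem{MMR} Y. Martel, F. Merle and P. Rapha\"el, \emph{Blow up for the critical generalized Korteweg--de Vries equation. I}, Acta Math. 212 (2014).
\bibitem{MP} Y. Martel and D. Pilod, \emph{Full family of flattening solitary waves for the mass critical generalized KdV equation}, arXiv:1903.10756.
\bibitem{MS} S. Masaki and J. Segata, \emph{Existence of a minimal non-scattering solution to the mass-subcritical generalized Korteweg--de Vries equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem{Me} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).
\bibitem{RS} P. Rapha\"el and J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011).
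\bibitem{RV} F. Ribaud and S. Vento, \emph{A note on the Cauchy problem for the 2D generalized Zakharov--Kuznetsov equations}, C. R. Math. Acad. Sci. Paris 350 (2012).
\bibitem{Ta} T. Tao, \emph{Two remarks on the generalised Korteweg--de Vries equation}, Discrete Contin. Dyn. Syst. 18 (2007).
\bibitem{We1} M. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).
\bibitem{We2} M. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985).
\bibitem{Wh} G. B. Whitham, \emph{Linear and Nonlinear Waves}, Wiley, 1974.
\bibitem{ZK} V. E. Zakharov and E. A. Kuznetsov, \emph{On three-dimensional solitons}, Sov. Phys. JETP 39 (1974).
\end{thebibliography}

\end{document}
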